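\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{example}[subsection]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}

\title{Smooth Hypersurfaces with Maximal Families of Linear Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every degree $d\geq 3$ and every characteristic $p$, we find the largest dimension of a family of $r$-planes on a smooth hypersurface of degree $d$ in $\PP^n$, once $n$ exceeds an explicit bound. The answer is read off from the base $p$ digits of $d$, and we classify the hypersurfaces attaining it. For $n\geq 2d$, it follows that the Debarre--de Jong prediction holds exactly when $d$ or $d+1$ has a single nonzero digit. For all $n\geq4$ and $d\geq4$, we show that only the Fermat hypersurfaces of degree $p^e+1$ carry a $(2n-6)$-dimensional family of lines. We also refine the bound of Page, Ryan and Smith for surfaces.
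\end{abstract}

\maketitle

\section{Introduction}

Page, Ryan and Smith proved that a smooth surface of degree $d>3$ in $\PP^3$ has at most $d^2(d^2-3d+3)$ lines, with equality only for the Fermat surface of degree $p^e+1$ in characteristic $p$ \cite{PRS}. In higher dimension the lines move in families, and the corresponding problem is to bound the dimension of the Fano scheme $F_r(X)$ of $r$-planes on a smooth hypersurface $X$. We give a bound that is sharp for \emph{each} degree in \emph{each} characteristic, and we describe the hypersurfaces attaining it.

Let $\fn=(t_0,\dots,t_r)\subseteq k[t_0,\dots,t_r]$. For an integer with base $p$ expansion $a=\sum a_ip^i$, let
$\fn^{[a]}=\prod_i(t_0^{p^i},\dots,t_r^{p^i})^{a_i}$
be the generalized Frobenius power of \cite{HTW}. In characteristic zero, let $\fn^{[a]}=\fn^a$. Define
\[
\nu_r(d)=\text{the number of monomials of degree $d$ in }\fn\cdot\fn^{[d-1]}.
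\]

\begin{theorem}\label{main}
Let $X=\mathbb V(f)\subseteq\PP^n$ be a smooth hypersurface of degree $d\geq3$ over an algebraically closed field. Let $r\geq1$, and assume that $n\geq2\nu_r(d)$. Then
\[
\dim F_r(X)\leq (r+1)(n-r)-\nu_r(d).
\]
Equality holds if and only if every monomial $x_0^{a_0}\cdots x_n^{a_n}$ appearing in $f$ satisfies
\begin{equation}\label{sparse}
\fn^{[a_0]}\cdots\fn^{[a_n]}\subseteq\fn\cdot\fn^{[d-1]}.
\end{equation}
Smooth hypersurfaces of this kind exist in every degree and characteristic, and for each of them $F_r(X)$ is an irreducible normal local complete intersection.
\end{theorem}

The number $\nu_r(d)$ is easy to compute. Write $d=\sum_{i\geq s}d_ip^i$ in base $p$, with $d_s\neq0$. If $p\nmid d$, then $\nu_r(d)=\prod_i\binom{d_i+r}{r}$. For lines, in all cases,
\begin{equation}\label{digits}
\nu_1(d)=(d_sp^s+1)\prod_{i>s}(d_i+1).
\end{equation}

\begin{definition}
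A hypersurface $\mathbb V(f)$ is \emph{$r$-sparse} if all monomials of $f$ satisfy \eqref{sparse}. Following \cite{KKP,PRS}, it is \emph{extremal} if $d=p^e+1$ with $e\geq1$ and $f\in(x_0^{p^e},\dots,x_n^{p^e})$.
\end{definition}

A smooth extremal hypersurface is projectively equivalent to the Fermat hypersurface of its degree \cite[Thm 6.1]{KKP}. For $d\geq3$, the smallest value of \eqref{digits} is $4$, and it occurs exactly for $d=3$ and $d=p^e+1$. This accounts for the resemblance between cubics and extremal hypersurfaces observed in \cite{PRS,Che23}. Our second theorem treats this case with no restriction on the dimension.

\begin{theorem}\label{extremal}
Let $X\subseteq\PP^n$ be a smooth hypersurface of degree $d\geq4$, with $n\geq4$. Then $\dim F_1(X)\leq2n-6$, with equality if and only if $X$ is extremal. In particular, a smooth threefold of degree at least four in $\PP^4$ that is covered by lines is projectively equivalent to a Fermat threefold of degree $p^e+1$ in characteristic $p$.
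\end{theorem}

The inequality is a standard tangent space estimate, and the content is the case of equality. Quartic threefolds were treated by Collino \cite{Col}.

\subsection{The Debarre--de Jong conjecture}
This conjecture predicts that $\dim F_1(X)=2n-3-d$ for all smooth $X$ with $n\geq d$, in characteristic zero or $p\geq d$. In characteristic zero, Harris, Mazur and Pandharipande proved this for $n$ very large \cite{HMP}. Beheshti and Riedl proved it for $n\geq2d-4$, along with an analogue for $r$-planes \cite{BR}; their ranges are somewhat better than ours, so Theorem \ref{main} is new only in positive characteristic. Lines when $p\geq d-1$ are studied in \cite{BMR}.

Fermat hypersurfaces of degree $p^e+1$ are the classical obstacle to removing the hypothesis on $p$. Cheng showed more generally that equations of a special $p$-adic shape impose few conditions on linear spaces, and studied the Fano schemes of general equations of each shape \cite{Che25}. Theorem \ref{main} is a converse, valid for all smooth hypersurfaces. Its proof also identifies the degrees in which the prediction survives.

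\begin{corollary}\label{ddj}
Let $p>0$, $d\geq3$ and $n\geq2d$. Then $\dim F_1(X)=2n-3-d$ for every smooth $X\subseteq\PP^n$ of degree $d$ if and only if $d$ or $d+1$ has exactly one nonzero digit in base $p$.
\end{corollary}

\subsection{Surfaces}
The digits of $d$ also restrict the number of lines on a surface.

\begin{theorem}\label{surfaces}
Let $S\subseteq\PP^3$ be a smooth surface of degree $d\geq4$ in characteristic $p>0$. Let $q$ be the largest power of $p$ dividing $2d(d-1)(d-2)$, and put $b=\max(q,2)$. Then $S$ contains at most
\[
(b^2+3b+1)d^2-4b(b+1)d
\]
lines.
\end{theorem}

For $p$ odd and $d=p^e+1$, this is the bound $d^2(d^2-3d+3)$ of \cite{PRS}. For $q=1$ it is the Salmon--Clebsch bound $d(11d-24)$, whose validity in positive characteristic was studied by Voloch \cite{Vol}; we claim no novelty for that case. Page, Ryan and Smith ask when a surface can have an abundance of lines. By Theorem \ref{surfaces}, in a fixed characteristic, faster than quadratic growth forces $d(d-1)(d-2)$ to tend to zero $p$-adically.

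\medskip

We do not settle two natural questions. First, does the inequality of Theorem \ref{main} hold for lines as soon as $n\geq\nu_1(d)-1$? This is the range of the Debarre--de Jong conjecture, and we miss it by a factor of about two. Second, does a smooth surface have $O(d^2)$ lines whenever $d-1$ is not a power of $p$?

\medskip

Each of the remaining sections proves one theorem. Section \ref{bound} proves Theorem \ref{main} by selecting $\nu_r(d)$ of the equations of $F_r(X)$ and showing that they always generate a prime complete intersection ideal. Section \ref{threefolds} proves Theorem \ref{extremal}: a Chern class computation shows that a surface of lines on a threefold puts at least $d^2(d^2-3d+3)$ lines on each smooth hyperplane section, so that \cite{PRS} applies. Section \ref{surf} proves Theorem \ref{surfaces} by bounding the order of contact of asymptotic lines.

The ground field $k$ is always algebraically closed, of characteristic $p\geq0$.

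\section{An upper bound on the dimension of the Fano scheme}\label{bound}

We deduce Theorem \ref{main} from the following result, whose first part holds for all $n$.

\begin{notation}\label{not}
Fix a smooth hypersurface $X=\mathbb V(f)\subseteq\PP^n$ of degree $d\geq3$. Let $\MM$ be the space of $(n+1)\times(r+1)$ matrices $M=(m_{ji})$, and expand
\[
f(Mt)=\sum_{|\alpha|=d}G_\alpha(M)\,t^\alpha .
\]
The form $G_\alpha$ has degree $\alpha_i$ in the $i$th column of $M$. Let $J$ be the set of $\alpha$ for which $t^\alpha\in\fn\cdot\fn^{[d-1]}$, and put $\nu=|J|=\nu_r(d)$. Define closed subschemes
\[
Z=\mathbb V(G_\alpha\mid\text{all }\alpha)\ \subseteq\ Z_J=\mathbb V(G_\alpha\mid\alpha\in J)\ \subseteq\ \MM .
\]
The locus of matrices of rank $r+1$ in $Z$ is a principal $\mathrm{GL}_{r+1}$-bundle over $F_r(X)$. Codimension in the Grassmannian therefore corresponds to codimension in $\MM$.
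\end{notation}

\begin{theorem}\label{ci}
Every irreducible component of $Z_J$ has codimension at least $\min\left(\nu,\frac{n+1}2\right)$ in $\MM$. If $n\geq2\nu$, then $Z_J$ is an integral normal complete intersection of codimension $\nu$.
\end{theorem}

\subsection{Sparse hypersurfaces}
By Lucas's theorem, $\fn^{[a]}$ is generated by the monomials $t^\beta$ of degree $a$ whose multinomial coefficient $\binom a\beta$ is nonzero in $k$. As $k$ is infinite, its degree $a$ part is the span of the $a$th powers of linear forms. Write $\fm=(x_0,\dots,x_n)$.

\begin{lemma}\label{sparselemma}
Let $f$ be a form of degree $d$, and let $r\geq1$.
\begin{enumerate}
\item[(i)] $\mathbb V(f)$ is $r$-sparse if and only if $G_\alpha=0$ for all $\alpha\notin J$.
\item[(ii)] If $f\in\fm\cdot\fm^{[d-1]}$, then $\mathbb V(f)$ is $r$-sparse.
\item[(iii)] The converse of (ii) holds if $p\nmid d$ and no digit of $d$ below the leading one equals $p-1$.
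\item[(iv)] If $d=p^e+1\geq4$, then $\mathbb V(f)$ is $r$-sparse if and only if it is extremal.
\end{enumerate}
\end{lemma}

\begin{proof}
The forms $f$ with $f(Mt)\in\fn\cdot\fn^{[d-1]}$ for all $M$ make up a vector space stable under scaling the variables. This space is therefore spanned by monomials. As the linear forms $\ell_j$ vary, the products $\ell_0^{a_0}\cdots\ell_n^{a_n}$ span the degree $d$ part of $\fn^{[a_0]}\cdots\fn^{[a_n]}$. This proves (i). In (ii), $f$ is a sum of products $\ell\cdot(\ell')^{d-1}$ of linear forms, and hence so is $f(Mt)$.

For (iii), note that $\fm\cdot\fm^{[d-1]}=\fm^{[d]}$ when $p\nmid d$. Suppose that a monomial $x_0^{a_0}\cdots x_n^{a_n}$ of degree $d$ is not in $\fm^{[d]}$. Then in some place $i$ the digits of the $a_j$ sum to at least $p$. Thus $p^{i+1}\leq d$, and $\prod_j\fn^{[a_j]}$ contains $t_0^{d-c}t_1^c$ for $c=(p-1)p^i$. Since $d_i\neq p-1$, we have $\binom dc=0$ in $k$, so \eqref{sparse} fails.

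For (iv), one direction is (ii). For the other, take a monomial of degree $d$ all of whose exponents are less than $p^e$. Either some exponent lies between $2$ and $d-2$, or all exponents are at most $1$. In both cases, substituting $t_0$ or $t_1$ for each variable can produce $t_0^{d-c}t_1^c$ with $2\leq c\leq d-2$. This is not in $\fn\cdot\fn^{[p^e]}$.
\end{proof}

\begin{example}\label{exist}
If $p\nmid d$, the Fermat hypersurface is smooth, and it is $r$-sparse by (ii). If $p\mid d$, take
\[
f=x_0^d+x_0x_1^{d-1}+x_1x_2^{d-1}+\dots+x_{n-1}x_n^{d-1}.
\]
This is also $r$-sparse by (ii). The vanishing of $\partial_0f,\dots,\partial_{n-1}f$ gives successively $x_1=\dots=x_n=0$, and then $f=0$ gives $x_0=0$. So $\mathbb V(f)$ is smooth.
\end{example}

\subsection{Critical loci}
For $\lambda\in k^J$, put $G_\lambda=\sum_{\alpha\in J}\lambda_\alpha G_\alpha$. Let $\Sigma_\lambda$ be the set of points of $Z_J$ at which $dG_\lambda=0$. We bound its dimension by intersecting with a diagonal, a device that goes back to Birch \cite{Bir}. The set $J$ is chosen so that this works in every characteristic.

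\begin{lemma}\label{critical}
If $\lambda\neq0$, then $\Sigma_\lambda$ has codimension at least $n+1$ in $\MM$.
\end{lemma}

\begin{proof}
For $c\in k^{r+1}$ and $x\in k^{n+1}$, let $M_{c,x}$ be the matrix with columns $c_0x,\dots,c_rx$. By the chain rule, $\partial G_\alpha/\partial m_{ji}$ is the coefficient of $t^\alpha$ in $t_i\,(\partial_jf)(Mt)$. Since $M_{c,x}t=(c\cdot t)x$, we obtain
\begin{equation}\label{diagonal}
\frac{\partial G_\lambda}{\partial m_{ji}}(M_{c,x})=P_i(c)\,\partial_jf(x),
\qquad
P_i(c)=\sum_{\alpha\in J,\ \alpha_i>0}\lambda_\alpha\binom{d-1}{\alpha-e_i}c^{\alpha-e_i}.
\end{equation}
Pick $\alpha\in J$ with $\lambda_\alpha\neq0$. By the definition of $J$, there is an index $i$ with $\alpha_i>0$ and $\binom{d-1}{\alpha-e_i}\neq0$ in $k$. So $P_i$ is a nonzero polynomial. Fix $c$ with $c_0P_i(c)\neq0$.

Suppose that $M_{c,x}\in\Sigma_\lambda$. By \eqref{diagonal}, all partial derivatives of $f$ vanish at $x$. Because $(d,0,\dots,0)\in J$, also $c_0^df(x)=0$. The smoothness of $X$ forces $x=0$. Thus the closed cone $\Sigma_\lambda$ meets the $(n+1)$-dimensional linear space $\{M_{c,x}\mid x\in k^{n+1}\}$ only at the origin, and the lemma follows.
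\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
For a nonzero subspace $\Lambda\subseteq k^J$, apply Lemma \ref{critical} to the fibers over $\PP(\Lambda)$ of the incidence variety $\{([\lambda],M)\mid M\in\Sigma_\lambda\}$. This gives
\begin{equation}\label{union}
\operatorname{codim}\bigcup_{0\neq\lambda\in\Lambda}\Sigma_\lambda\ \geq\ n+2-\dim\Lambda .
\end{equation}

Let $Z_0$ be a component of $Z_J$ of codimension $c<\nu$. At each point of $Z_0$, the differentials $dG_\alpha$ with $\alpha\in J$ span a space of dimension at most $c$. Hence $Z_0$ lies in the union in \eqref{union} for any $\Lambda$ of dimension $c+1$. So $c\geq n+1-c$, which is the first statement.

Now let $n\geq2\nu$. By the first statement, $Z_J$ is a complete intersection of codimension $\nu$. Its singular locus is the union in \eqref{union} for $\Lambda=k^J$, which has codimension at least $n+2-\nu\geq\nu+2$ in $\MM$. By Serre's criterion, $Z_J$ is normal. Being a cone, it is connected, and therefore integral.
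\end{proof}

\subsection{The case of equality}
We can now prove the main theorem and its corollary.

\begin{proof}[Proof of Theorem \ref{main}]
The inequality follows from Theorem \ref{ci}, because $Z\subseteq Z_J$.

Suppose that equality holds. Then $Z$ has a component of codimension $\nu$, which must be all of $Z_J$. Consequently every $G_\beta$ lies in the prime ideal $(G_\alpha\mid\alpha\in J)$. All these forms have total degree $d$, so $G_\beta$ is a $k$-linear combination of the $G_\alpha$ with $\alpha\in J$. Comparing degrees in the separate columns shows that $G_\beta=0$ for $\beta\notin J$. By Lemma \ref{sparselemma}(i), $X$ is $r$-sparse.

Conversely, if $X$ is $r$-sparse, then $Z=Z_J$ as schemes. The matrices of rank at most $r$ have codimension $n+1-r$, and this exceeds $\nu$ because $n\geq 2\nu$ and $\nu\geq r+1$. So the matrices of rank $r+1$ are dense in $Z$. By Theorem \ref{ci}, $F_r(X)$ is an irreducible normal local complete intersection of codimension $\nu$. Example \ref{exist} gives existence.
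\end{proof}

\begin{proof}[Proof of \eqref{digits} and Corollary \ref{ddj}]
Take $r=1$. The digits of $d-1$ are $p-1$ in the places below $s$, then $d_s-1$, and then $d_i$ in the places $i>s$. By Lucas's theorem, the exponents of $t_1$ occurring in $J$ are the distinct integers
\[
j+\sum_{i>s}j_ip^i,\qquad 0\leq j\leq d_sp^s,\quad 0\leq j_i\leq d_i .
\]
This proves \eqref{digits}. These integers exhaust $\{0,\dots,d\}$ exactly when either $d=d_sp^s$, or all digits of $d$ below the leading one equal $p-1$. Thus $\nu=d+1$ exactly when $d$ or $d+1$ has one nonzero digit.

If $\nu=d+1$, then $Z=Z_J$. As $n\geq2d$, Theorem \ref{ci} shows that every component of $Z$ has codimension greater than $d$, hence equal to $d+1$. The matrices of rank at most one have codimension $n>d+1$, so $\dim F_1(X)=2n-3-d$. If instead $\nu\leq d$, then $n\geq2\nu$, and Theorem \ref{main} provides a smooth $X$ with $\dim F_1(X)=2n-2-\nu>2n-3-d$.
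\end{proof}

\section{The largest families of lines lie on extremal hypersurfaces}\label{threefolds}

In this section we prove Theorem \ref{extremal}. We use the following result.

\begin{theorem}[{\cite[Thm 1.1]{PRS}}]\label{prs}
A smooth surface of degree $d>3$ in $\PP^3$ has at most $d^2(d^2-3d+3)$ lines, and it has exactly this number if and only if it is extremal.
\end{theorem}

The main step is the next proposition. The number in Theorem \ref{prs} arises here for a quite different reason.

\begin{proposition}\label{many}
Let $X\subseteq\PP^4$ be smooth of degree $d\geq4$, and suppose that $\dim F_1(X)\geq2$. Then every smooth hyperplane section of $X$ contains at least $d^2(d^2-3d+3)$ lines.
\end{proposition}

\subsection{Tangent spaces}
Write $\PP^n=\PP(V)$. For a line $L=\PP(\hat L)$ on $X=\mathbb V(f)$, let $W_L\subseteq H^0(L,\cO(d-1))$ be the image of the map $v\mapsto(\partial_vf)|_L$ on $V$. This map kills $\hat L$. The following computation is standard.

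\begin{lemma}\label{tangent}
Let $X\subseteq\PP^n$ be a hypersurface of degree $d\geq4$ that is smooth along a line $L\subseteq X$. The tangent space to $F_1(X)$ at $L$ has dimension at most $2n-6$, with equality if and only if $\dim W_L=2$.
\end{lemma}

\begin{proof}
The tangent space is the kernel of the map $\operatorname{Hom}(\hat L,V/\hat L)\to H^0(L,\cO(d))$ induced by $df$. The source has dimension $2n-2$, and the image is $W_L\cdot H^0(L,\cO(1))$. As $W_L$ has no base points, it contains coprime forms $P$ and $Q$ of degree $d-1$. They have no linear syzygy, so the image has dimension at least $4$.

The dimension is exactly $4$ if and only if $W_L$ maps into the socle of $k[t_0,t_1]/(P,Q)$. The socle lies in degree $2d-4\neq d-1$, so this means that $W_L=\langle P,Q\rangle$.
\end{proof}

For smooth $X$, we conclude that $\dim F_1(X)\leq2n-6$. Moreover, an irreducible component of dimension $2n-6$ is a smooth connected component of $F_1(X)$, and $\dim W_L=2$ at \emph{every} one of its points. For $n=3$, the lemma says that $F_1(X)$ is finite and reduced.

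\subsection{Chern numbers}
Let $X$ be as in Proposition \ref{many}, and let $F$ be a two-dimensional component of $F_1(X)$. It is a smooth projective surface. Let $\cS\subseteq V\otimes\cO_F$ be the tautological bundle, let $\pi\colon U=\PP(\cS)\to F$ be the universal line, and let $\mathrm{ev}\colon U\to X$ be the evaluation map. Put
\[
m=d-1,\qquad \sigma=c_1(\cS^\vee),\qquad c=c_2(\cS^\vee),\qquad h=c_1(\mathrm{ev}^*\cO_X(1)).
\]

\begin{lemma}\label{chern}
There is a positive integer $u$ such that
\[
\deg\sigma^2=(m^2+1)u\qquad\text{and}\qquad\deg c=(m^2-m+1)u.
\]
Furthermore, $K_F$ is numerically equivalent to $(2m-3)\sigma$.
\end{lemma}

\begin{proof}
The map $V\otimes\cO_F\to\pi_*\cO_U(mh)$ given by the partial derivatives has constant rank two and kills $\cS$. Let $\cW$ be its image, and let $\cL$ be its kernel modulo $\cS$. Then $V\otimes\cO_F$ is filtered with graded pieces $\cS$, $\cL$, $\cW$, which are vector bundles of ranks $2$, $1$, $2$.

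We work with rational coefficients. Since $X$ is smooth, $\pi^*\cW\to\cO_U(mh)$ is surjective. So $\pi^*\cW^\vee(mh)$ has a nowhere vanishing section, whence
\[
m^2h^2-mh\,c_1(\cW)+c_2(\cW)=0.
\]
The Chow ring of $U$ is free over that of $F$ with basis $1,h$, and $h^2=\sigma h-c$. Therefore $c_1(\cW)=m\sigma$ and $c_2(\cW)=m^2c$.

The filtration now gives $c_1(\cL)=-(m-1)\sigma$. Taking the second Chern character, it also gives
\[
(\sigma^2-2c)+(m-1)^2\sigma^2+m^2(\sigma^2-2c)=0,
\]
that is, $(m^2-m+1)\sigma^2=(m^2+1)c$. The two coefficients are coprime and $\sigma$ is ample, so the first assertion follows.

Finally, the rank two subbundle $\cS^\vee\otimes\cL$ of $\cS^\vee\otimes(V/\cS)$ is killed by $df$, so it equals $T_F$. Hence $K_F=-\sigma-2c_1(\cL)=(2m-3)\sigma$.
\end{proof}

Next we use the incidence class, familiar from the Fano surfaces of cubic and extremal threefolds \cite{CG,Che23}.

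\begin{lemma}\label{divisible}
The integer $u$ is divisible by $d^2$.
\end{lemma}

\begin{proof}
Fix a line $L_0\subseteq X$, and consider the integral divisor class $C=\pi_*\mathrm{ev}^*[L_0]$ on $F$. By the Grothendieck--Lefschetz theorem, valid in all characteristics, $\operatorname{Pic}X$ is generated by the hyperplane class $H$ \cite[IV, Cor 3.2]{Har}. So for a curve $B\subseteq F$ we have $\mathrm{ev}_*\pi^*B=aH$, where $ad=h^2\cdot\pi^*B=\sigma\cdot B$. The projection formula gives $C\cdot B=L_0\cdot aH=a$. Thus $dC$ is numerically equivalent to $\sigma$, and
\begin{equation}\label{square}
d^2\,C^2=(d^2-2d+2)\,u .
\end{equation}

If $d$ is odd, then $d^2-2d+2$ is prime to $d$, and we are done. If $d$ is even, then $K_F\cdot C=(2m-3)d\,C^2$ is even, so $C^2$ is even by Riemann--Roch. Divide \eqref{square} by two. Since $(d^2-2d+2)/2\equiv1\pmod d$, we again find that $d^2\mid u$.
\end{proof}

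\begin{proof}[Proof of Proposition \ref{many}]
The linear form defining a smooth hyperplane section $S$ gives a section of $\cS^\vee$ on $F$. Its zero scheme is a closed subscheme of $F_1(S)$, so it is finite and reduced. It therefore consists of $\deg c=(d^2-3d+3)u$ distinct lines. By Lemma \ref{divisible}, $u\geq d^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
The inequality follows from Lemma \ref{tangent}. Suppose that $X$ is extremal. A general linear surface section is smooth and extremal, so $X$ contains lines by Theorem \ref{prs}. By Lemma \ref{sparselemma}, $Z$ is defined by four equations. Hence $\dim F_1(X)=2n-6$.

Conversely, let $F\subseteq F_1(X)$ be a component of dimension $2n-6$. We argue by induction on $n$, and first show that a general hyperplane section of $X$ is extremal. Such a section is smooth by Bertini's theorem. For $n=4$, the claim follows from Proposition \ref{many} and Theorem \ref{prs}.

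For $n\geq5$, let $I$ be the variety of pairs $(L,\Pi)$ with $L\in F$ and $\Pi$ a hyperplane containing $L$. It is irreducible of dimension $3n-8$. For a given $L$, the hyperplanes through $L$ form a $\PP^{n-2}$, and those tangent to $X$ at a point of $L$ form a curve in it. Choose $\Pi$ off this curve. Applying Lemma \ref{tangent} to $X\cap\Pi$, we see that the fiber of $I\to(\PP^n)^\vee$ has dimension at most $2n-8$ at $(L,\Pi)$. Therefore $I\to(\PP^n)^\vee$ is surjective, and all its fibers have dimension at least $2n-8=2(n-1)-6$. By induction, a general hyperplane section is extremal.

In particular, $p>0$ and $d=p^e+1$. A general line of $\PP^n$ lies in a general hyperplane, so $f(Mt)\in\fn\cdot\fn^{[d-1]}$ for general $M\in\MM$, where $r=1$. Thus $G_\alpha=0$ for all $\alpha\notin J$, and $X$ is extremal by parts (i) and (iv) of Lemma \ref{sparselemma}.
\end{proof}

\section{A refined bound for surfaces}\label{surf}

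We now prove Theorem \ref{surfaces}. The argument extends the classical construction of the flecnodal divisor (see \cite[\S11.2]{EH}) to higher orders of contact. As in Voloch's work \cite{Vol}, unexpectedly high contact is detected through inseparability.

\begin{notation}
Let $\Phi$ be the five-dimensional variety of flags $(x,\ell)$, where $\ell\subseteq\PP^3$ is a line and $x\in\ell$. Let $\cS$ and $\cQ$ be the pullbacks of the tautological subbundle and quotient bundle of the Grassmannian. Write $h$ for the hyperplane class of the point $x$, and put $\sigma=c_1(\cS^\vee)$. The cotangent line to $\ell$ at $x$ has class $\xi=\sigma-2h$.

Let $C_j\subseteq\Phi$ be the scheme where the $j$-jet of $f|_\ell$ at $x$ vanishes. Then $T=C_1$ is the projectivized tangent bundle of $S$. On $T$ we have $h^3=0$, $h^2\xi=d$ and $h\xi^2=d(d-4)$. So
\[
B(a,a'):=h(dh+a\xi)(dh+a'\xi)=(a+a')d^2+aa'd(d-4),
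\]
and the bound to be proved is $B(b,b+1)$.

For an irreducible $Y\subseteq T$ of dimension at least two, let $\kappa(Y)$ be the order of $f|_\ell$ at $x$ for general $(x,\ell)\in Y$. It is finite, since $S$ has finitely many lines. The coefficient of order $\kappa(Y)$ is a nonzero section of a line bundle of class $dh+\kappa(Y)\xi$ on $Y$. For a line $L\subseteq S$, let $\tilde L=\{(x,L)\mid x\in L\}$. The section vanishes on every $\tilde L$ contained in $Y$.

Finally, $W_L=\langle P,Q\rangle$ defines a map $L\to\PP^1$ of degree $d-1$. Let $q_L$ be its inseparable degree. Since $q_L\mid d-1$, we have $q_L\leq q$.
\end{notation}

\begin{lemma}\label{local}
Consider a general point of $\tilde L$. If $q_L>1$, then at this point $\dim C_{q_L}\leq2$ and $\dim C_{q_L+1}\leq1$. If $q_L=1$, then $C_2\to S$ is \'etale at this point.
\end{lemma}

\begin{proof}
Choose affine coordinates $t,y,z$ with $L=\mathbb V(y,z)$, so that $f\equiv yP(t)+zQ(t)$ modulo $(y,z)^2$. On a nearby line $y=a_0+a_1t$, $z=a_2+a_3t$, the restriction of $f$ is $a_0P+a_1tP+a_2Q+a_3tQ$ to first order in the $a_i$. Hence the Jacobian of the equations of $C_j$, at the point $t=\tau$ of $\tilde L$, has the same rank as the map taking $\langle P,tP,Q,tQ\rangle$ to $j$-jets at $\tau$.

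For general $\tau$, the pencil $\langle P,Q\rangle$ has members of orders $0$ and $q_L$ at $\tau$. Multiplying them by $t-\tau$ gives elements of orders $1$ and $q_L+1$. If $q_L>1$, these four orders are distinct, which proves the first statement. If $q_L=1$, the orders $0,1,2$ show that $C_2$ is smooth of dimension two. The element of order two is tangent to the fiber of $T\to S$ but not to $C_2$. So $C_2\to S$ is \'etale.
\end{proof}

On $T$, the bundle $\cS^\vee$ surjects onto $\cO(h)$, and $df$ gives a surjection $\cQ\to\cO((d-1)h)$. Hence
\begin{equation}\label{bidegree}
c_2(\cS^\vee)=h(\sigma-h),\qquad c_2(\cQ)=(d-1)h\,(\sigma-(d-1)h).
\end{equation}
As $\cQ$ is globally generated, $c_2(\cQ)\cdot Y\geq0$ for every surface $Y\subseteq T$. This says that
\begin{equation}\label{positive}
h\xi\cdot Y\geq(d-3)h^2\cdot Y\geq0 .
\end{equation}

\begin{proposition}\label{contact}
Let $L\subseteq S$ be a line, and let $Y\subseteq T$ be an irreducible surface containing $\tilde L$.
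\begin{enumerate}
\item[(i)] If $q_L>1$, then $\kappa(T)\leq q$ and $\kappa(Y)\leq q+1$.
\item[(ii)] If $q_L=1$, then $\kappa(T)=2$ and $\kappa(Y)\leq q+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Everything but the last inequality follows at once from Lemma \ref{local}. So let $q_L=1$; we may assume that $\kappa(Y)\geq3$. Then $Y$ is a component of $C_2$ along which $C_2$ is generically reduced, and $Y$ dominates $S$. Since $C_2$ is defined by a quadratic form on the fibers of $T\to S$, the degree $\delta$ of $Y\to S$ is $1$ or $2$.

The map from $Y$ to the Grassmannian is generically finite onto its image. Let $q'$ be its inseparable degree. At a general point $(x,\ell)\in Y$, the fiber of $C_2$ over $\ell$ has length $q'$. This fiber is defined in $\ell$ by $f|_\ell$ and its first two Hasse derivatives, each of which vanishes at $x$ to order at least $\kappa(Y)-2$. So $\kappa(Y)\leq q'+2$.

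Both classes in \eqref{bidegree} come from the Grassmannian, so their degrees on $Y$ are divisible by $q'$. Therefore $q'$ divides
\[
\bigl((d-1)c_2(\cS^\vee)-c_2(\cQ)\bigr)\cdot Y=(d-1)(d-2)\,h^2\cdot Y=\delta\,d(d-1)(d-2),
\]
and $q'\leq q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
We may assume that $S$ contains a line. All the curves $\tilde L$ lie on an effective divisor $\sum m_iY_i$ in $T$ of class $dh+\kappa(T)\xi$. Let $\kappa$ be the largest value of $\kappa(Y_i)$ among the components containing some $\tilde L$. Since $h$ is nef and $h\cdot\tilde L=1$, the component $Y_i$ contains at most $h(dh+\kappa(Y_i)\xi)\cdot Y_i$ of the curves $\tilde L$. By \eqref{positive}, the number of lines on $S$ is at most
\[
\sum_i m_i\,h(dh+\kappa\xi)\cdot Y_i=B(\kappa(T),\kappa).
\]

Now apply Proposition \ref{contact}. If $q_L>1$ for every line, this is at most $B(q,q+1)$, and $b=q$. Otherwise it is at most $B(2,q+2)$. For $q=1$, the latter equals $B(b,b+1)$. The value $q=2$ does not occur, because $4$ divides $2d(d-1)(d-2)$. For $q\geq3$, we have $q+4\leq2q+1$ and $2(q+2)\leq q(q+1)$, so $B(2,q+2)\leq B(q,q+1)$.
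\end{proof}

\end{document}
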